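# Order of contact and the Falconer conjecture for non-smooth norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Falconer's conjecture predicts that a planar set of Hausdorff dimension greater than 1 has a distance set of positive length. It has recently been proved for the Euclidean norm, and it fails for polygonal norms and for some strictly convex ones. We prove it for every norm whose unit circle has contact of order 2 with its tangents on a set of positive length. No smoothness is assumed, and the curvature may vanish almost everywhere. More generally, if the order of contact is $p$ on a set of positive length, then dimension greater than $2-1/(p-1)$ suffices. We also show that uniform convexity of power type does not imply the conjecture.

Mathematics Subject Classification: 28A78, 42B10.

## §0. INTRODUCTION

Falconer [F86] conjectured that the Euclidean distance set of a planar set of Hausdorff dimension greater than 1 has positive Lebesgue measure, and proved this for dimension greater than 3/2. The exponent was lowered to 4/3 by Wolff [W99] and to 5/4 by Guth, Iosevich, Ou and Wang [GIOW20]. A proof of the full conjecture was recently released by OpenAI [OAI26]; other accounts of it are given in [BIY26], [CFLQX26] and [ILLLR26].

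The question makes sense in any two-dimensional normed space $X$. Let $BX$ be the unit ball of $X$, and put
$$\Delta_X(E)=\{\|x-y\|_X:\ x,y\in E\}.$$
We write $\dim(E)$ for Hausdorff dimension and $|\cdot|_1$ for Lebesgue measure on the line. The following terminology is taken from [KŁ04].

**Definition 0.1.** The *$\alpha$-Falconer conjecture* holds in $X$ if $|\Delta_X(E)|_1>0$ for all Borel sets $E\subset X$ with $\dim(E)>\alpha$.

The answer depends on the shape of $BX$. Konyagin and Łaba [KŁ04] found sets of dimension 2 with $|\Delta_X(E)|_1=0$ for almost all polygonal norms, and Falconer [F05] found them for all polygonal norms. Bishop, Drillick and Ntalampekos [BDN21] gave such examples for certain strictly convex $C^1$ norms.

In the positive direction, the 5/4-Falconer conjecture holds if $\partial BX$ is $C^\infty$ and positively curved [GIOW20]. Without smoothness, one has the result of Iosevich and Łaba [IŁ05]. They obtained the exponent 3/2 under the case $p=2$ of the condition
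$$\operatorname{diam}\{x\in BX:\ x\cdot v\ge \max_{y\in BX}y\cdot v-\epsilon\}\le C\epsilon^{1/p}\qquad(|v|=1,\ \epsilon>0).\tag{0.1}$$
For general $p$, the same argument gives the exponent $2-1/p$.

We show that the conjecture requires neither smoothness nor curvature. It is enough that the boundary bends at the right rate, on a logarithmic scale, at a set of points of positive length.

**Definition 0.2.** Suppose that $\partial BX$ has a unique tangent line $T_P$ at $P$. Let $\underline p(P)$ and $\overline p(P)$ be the lower and upper limits of
$$\frac{\log\operatorname{dist}(P',T_P)}{\log|P'-P|}$$
as $P'\to P$ along $\partial BX$. If they agree, their common value is the *order of contact* at $P$.

**Theorem 1.** *Let $2\le p<\infty$. If the order of contact equals $p$ on a subset of $\partial BX$ of positive length, then the $\big(2-\frac1{p-1}\big)$-Falconer conjecture holds in $X$.*

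*Moreover, for each $\alpha\in(2-\frac1{p-1},2)$ there is an $\varepsilon=\varepsilon(p,\alpha)>0$ such that the $\alpha$-Falconer conjecture holds whenever $p-\varepsilon<\underline p\le\overline p<p+\varepsilon$ on a set of positive length.*

**Corollary 2.** *The 1-Falconer conjecture holds in $X$ if $\overline p\le2$ on a set of positive length. In particular, it holds in each of the following cases:*

*(a) $\partial BX$ has positive curvature on a set of positive length;*

*(b) $\partial BX$ is of class $C^{1,1}$, whether or not $BX$ is strictly convex;*

*(c) condition (0.1) holds for $p=2$, or merely for every $p>2$.*

The exponent 1 cannot be lowered for any norm, since a line contains a set of dimension 1 whose difference set has measure 0.

Theorem 1 also covers norms with no curvature. Let an arc of $\partial BX$ be the graph of a function whose derivative is the distribution function of a random number with independent binary digits, the $n$-th digit having probabilities $(1\pm a_n)/2$.

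- If $a_n=a\in(0,1)$, the law of large numbers shows that the order of contact is $2-\frac12\log_2(1-a^2)$ almost everywhere on the arc. Thus every $p>2$ occurs.
- If $a_n=1/(2\sqrt n)$, the order is 2 almost everywhere, so the 1-Falconer conjecture holds. By Kakutani's theorem, however, the curvature of the arc vanishes almost everywhere.

By the second part of Theorem 1, the exponent which follows from (0.1) tends to 1 as $p\to2$. For large $p$, on the other hand, (0.1) does not imply the conjecture.

**Theorem 3.** *For every $p>4$ there is a norm satisfying (0.1) for which the $\alpha$-Falconer conjecture fails for all $\alpha<2-4/p$.*

These results fall short of a classification of the norms for which the conjecture holds. We do not know whether the exponent in Theorem 1 is sharp when $p>2$.

The plan of the proof is due to OpenAI [OAI26], and we learned it from [ILLLR26] and [BIY26]. One alternates between a count of nearly equal distances and a Mattila-type integral [M87], discards bad directions at carefully chosen scales, and pays for each step with a minimum taken over two separated scales. The removal of bad directions goes back to [KS19] and [GIOW20].

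In those accounts, the passage between the two quantities uses stationary phase expansions to high order. Our curves have no such expansions. We use instead a positive quadratic form built from tubes, whose width is changed one scale at a time (Lemmas 2.4, 2.6 and 2.7). This needs only convexity and the order of contact. No result of [OAI26] is assumed.

## §1. PROOF OF THEOREM 1

We write $A\ll B$ if $A=O(B)$, and $A\asymp B$ if $A\ll B\ll A$. Given coordinates in $X$, let $\operatorname{sl}(z)=z_2/z_1$ and $g(\theta)=\|(1,\theta)\|_X$. Let $g'$ be the right derivative of the convex function $g$, and put
$$\omega(\theta)=(g(\theta)-\theta g'(\theta),\,g'(\theta)),\qquad n(\theta)=(-\theta,1).$$
Then
$$\det(\omega(\theta),n(t))=\omega(\theta)\cdot(1,t)=g(\theta)+g'(\theta)(t-\theta),\qquad d\omega(t)=n(t)\,dg'(t).\tag{1.1}$$
If $z_1>0$ and $t=\operatorname{sl}(z)$, convexity gives
$$\big|\,\|z\|_X-\omega(\theta)\cdot z\,\big|\le z_1|t-\theta|\,|g'(t)-g'(\theta)|.\tag{1.2}$$

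Fix an even function $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$, $\hat\chi\ge0$ and $\int\chi=1$. For $z_1\neq0$,
$$\int 2^w\chi(2^wn(\theta)\cdot z)\,d\theta=|z_1|^{-1}.\tag{1.3}$$

Theorem 1 will follow from the next statement.

**Theorem 4.** *Let $k\ge1$ and $2-1/k<s<2$. There is an $\varepsilon>0$ with the following property. Suppose that*
$$\tfrac12\le\omega(\theta)\cdot(1,t)\le2\qquad(\theta,t\in[-1,2]),\tag{1.4}$$
*and that $\Theta\subset[0,1]$ is a compact set such that*
$$|t-\theta|^{k+\varepsilon}\ll|g'(t)-g'(\theta)|\ll|t-\theta|^{k-\varepsilon}\qquad(\theta\in\Theta,\ t\in[-1,2]).\tag{1.5}$$
*Let $\mu_1,\mu_2$ be probability measures with compact supports in $[0,1)^2$ and with $\mu_i(B(x,r))\ll r^s$. Assume that $x_1>y_1$ for all $x\in\operatorname{supp}\mu_1$, $y\in\operatorname{supp}\mu_2$. Then the map $(x,y)\mapsto\|x-y\|_X$ takes the restriction of $\mu_1\times\mu_2$ to $\{\operatorname{sl}(x-y)\in\Theta\}$ to an absolutely continuous measure.*

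**Proof of Theorem 1.** It suffices to prove the second assertion. Take $\varepsilon$ from Theorem 4 with $k=p-1$ and $s=\alpha$.

Let $P$ be a density point of the set in the hypothesis. As a basis of $X$ we use $P$ and a short tangent vector at $P$. Then $g(0)=1$ and $g'$ is small on $[-1,2]$, so that (1.4) holds.

The distance from $(1,t)/g(t)$ to the tangent at $(1,\theta)/g(\theta)$ is comparable to $R(t)=g(t)-\omega(\theta)\cdot(1,t)$. By convexity,
$$R(t)\le|t-\theta|\,|g'(t)-g'(\theta)|\le R(2t-\theta).$$
Hence the inequalities in (1.5) hold for a set of $\theta\in[0,1]$ of positive measure, with constants depending on $\theta$. We choose a compact subset $\Theta$ with $|\Theta|_1>0$ on which the constants are uniform.

Let $\dim(E)>s$. After a dilation and a translation, Frostman's lemma gives a probability measure $\mu$ on a compact subset of $E\cap(0,1)^2$ with $\mu(B(x,r))\ll r^s$. Since $s>1$, the function $|x-y|^{-1}$ is $\mu\times\mu$-integrable. By the Cauchy–Schwarz inequality,
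$$\iint 2^w\chi(2^wn(\theta)\cdot(x-y))\,d\mu(x)\,d\mu(y)\gg1\qquad(\theta\in[0,1],\ w\ge0).$$
Integrate this against a continuous, compactly supported $\varphi\ge1_\Theta$, and let $w\to\infty$. The $\theta$-integral is $\ll|x-y|^{-1}$, so (1.3) and dominated convergence yield
$$\iint\varphi(\operatorname{sl}(x-y))\,|x_1-y_1|^{-1}\,d\mu(x)\,d\mu(y)\gg|\Theta|_1 .$$

Letting $\varphi$ decrease to $1_\Theta$, we see that the pairs with slope in $\Theta$ have positive measure. Therefore there are closed discs $B_1,B_2$, with $x_1>y_1$ on $B_1\times B_2$, whose product contains a set of such pairs of positive measure. Theorem 4, applied to the normalized restrictions of $\mu$ to $B_1$ and $B_2$, gives $|\Delta_X(E)|_1>0$. ∎

**Proof of Corollary 2.** A convex function is twice differentiable almost everywhere. Hence $\underline p\ge2$ almost everywhere, and the first claim follows from Theorem 1.

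The order of contact is 2 wherever the curvature exists and is positive, which gives (a). In case (b), the angle of the tangent is a non-constant Lipschitz function of arc length, so (a) applies. Finally, (0.1) implies $\overline p\le p$, which gives (c). ∎

## §2. PROOF OF THEOREM 4

We will use Orponen's theorem on radial projections [O19], in the form stated in [GIOW20].

**Theorem A.** *For each $s>1$ there is a $p_0>1$ with the following property. Let $\mu_1,\mu_2$ be measures with disjoint compact supports in $\mathbb R^2$ and with $\mu_i(B(x,r))\ll r^s$. Then the radial projection of $\mu_2$ from $x$ has a density $\varrho_x\in L^{p_0}(S^1)$ for $\mu_1$-almost all $x$, and $\int\|\varrho_x\|_{p_0}^{p_0}\,d\mu_1(x)<\infty$.*

Put $\kappa=1/k$ and $\sigma=s-2+\kappa>0$. Let $\tau>0$ be small in terms of $k$ and $\sigma$, and set $\varepsilon=\tau^5$. For a large integer $N$, put
$$K=\lceil\tau N\rceil,\qquad L=2^{\tau^2N},\qquad U=\lceil\tau^4N\rceil .$$
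Constants denoted by $C$ depend only on $k$. Those implied by $\ll$ may depend on anything except $N$. We write $A\lessapprox B$ if $A\le2^{C\varepsilon N}B$ for all large $N$. A term is *negligible* if it is $O(2^{-AN})$ for every $A$.

Let $\Theta[\rho]$ be the closed $\rho$-neighbourhood of $\Theta$, where $2^{-N}\le\rho\le1$. By (1.5) and (1.1), if $\theta$ and $t$ are within $\rho$ of the same point of $\Theta$, then
$$|g'(\theta)-g'(t)|+|\omega(\theta)-\omega(t)|\lessapprox\rho^k.\tag{2.1}$$
Moreover, if $Z$ is an interval of length $\lessapprox\rho^k$, then
$$|\{\theta\in\Theta[\rho]:\ g'(\theta)\in Z\}|_1\lessapprox\rho.\tag{2.2}$$
Indeed, $\{g'\in Z\}$ is an interval. If it meets $\Theta$, we apply (1.5). If it does not, its intersection with $\Theta[\rho]$ has measure at most $2\rho$.

For a positive measure $\nu$ on $\mathbb R$, let $\operatorname{col}_\delta(\nu)=\nu\times\nu\{|t-t'|\le\delta\}$. We will use the following elementary facts, in which $A\ge1$ and $c\in\mathbb R$:
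$$\begin{gathered}\operatorname{col}_\delta(\nu)\asymp\delta\int_{|r|\le1/\delta}|\hat\nu(r)|^2dr,\qquad \operatorname{col}_{A\delta}(\nu)\ll A\operatorname{col}_\delta(\nu),\\ \nu\times\nu'\{|t-t'-c|\le\delta\}\ll\big(\operatorname{col}_\delta(\nu)\operatorname{col}_\delta(\nu')\big)^{1/2}.\end{gathered}\tag{2.3}$$

Let $\mu$ be one of $\mu_1,\mu_2$. Denote by $Q_j(x)$ the dyadic square of side $2^{-j}$ which contains $x$, and put $f_x(j)=-\log_2\mu(Q_j(x))$. We discard all $x$ such that $f_x(j)-f_x(i)>2(j-i)+\varepsilon N$ for some $0\le i<j\le N$. These points have total mass at most $N^22^{-\varepsilon N}$. We sort the others into $O(1)$ *classes*, according to the integer parts of $f_x(j)/(\varepsilon N)$ at the multiples $j\le N$ of $\lceil\varepsilon N\rceil$.

Until the end of Lemma 2.8, we fix a class $Y$. Let $f=f_x$ for one $x\in Y$, and put
$$F(j)=f(j)-(2-\kappa)j .$$
Let $\mathcal D_j$ be the family of dyadic squares of side $2^{-j}$ which meet $Y$, let $Y_j$ be their union, and put $\mu^j=\mu|_{Y_j}$. Then $Y_N=Y$, and
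$$\begin{gathered}2^{-f(j)}\lessapprox\mu(Q)\lessapprox2^{-f(j)}\quad(Q\in\mathcal D_j),\\ F(0)=0,\qquad F(j)\ge\sigma j-O(1),\qquad |F(j)-F(i)|\le2|j-i|+\varepsilon N.\end{gathered}\tag{2.4}$$
In particular, a square of $\mathcal D_i$ contains $\lessapprox2^{f(j)-f(i)}$ squares of $\mathcal D_j$.

Let $\Theta_N=\Theta[2^{-N/(1+k)}]$, and let $c_Q$ be the centre of $Q$. For $Q\in\mathcal D_j$, we define the set $G(Q)$ of *good directions* to consist of those $\theta\in\Theta_N$ which satisfy two conditions. First, for all integers $0\le\ell\le j$,
$$\begin{aligned}\#\{Q'\in\mathcal D_j:\ |c_Q-c_{Q'}|\le2^{\ell-j+1},\ &|n(\theta)\cdot(c_Q-c_{Q'})|\le L2^{-j}\}\\ &\le L^2\,2^{(1-\kappa)\ell+F(j)-\min_{[j-\ell,j]}F}.\end{aligned}\tag{2.5}$$
Second, for all integers $0\le\ell\le\min(N-j,\frac{kN}{1+k})$,
$$\begin{aligned}\mu^{j+\ell}\times\mu^{j+\ell}\{(x,y)\in Q\times Q:\ &|\omega(\theta)\cdot(x-y)|\le L2^{-j-\ell}\}\\ &\le L^2\,2^{-\ell-2f(j)+F(j)-\min_{[j,j+\ell]}F}.\end{aligned}\tag{2.6}$$

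**Lemma 2.1.** *We have $|\Theta_N\setminus G(Q)|_1\lessapprox L^{-1}$.*

**Proof.** By Chebyshev's inequality, it suffices to show that the integral over $\Theta_N$ of each left side is $\lessapprox L^{-1}$ times the right side.

There are $\lessapprox2^{f(j)-f(i)}$ squares $Q'$ with $|c_Q-c_{Q'}|\asymp2^{-i}$. Each of them is counted in (2.5) for a set of $\theta$ of measure $\ll L2^{i-j}$. Summing over $j-\ell\le i\le j$ gives the claim for (2.5).

Let $\xi\mapsto\Phi(\xi)$ be the squared modulus of the Fourier transform of $\mu^{j+\ell}|_Q$. By (2.3), the left side of (2.6) is
$$\ll L2^{-j-\ell}\int_{|r|\le2^{j+\ell}}\Phi(r\omega(\theta))\,dr.$$
The range $|r|\le2^j$ contributes $\lessapprox L2^{-\ell-2f(j)}$.

Consider $|r|\asymp2^i$ with $j<i\le j+\ell$. Since $Q$ has side $2^{-j}$, we have, up to a negligible term,
$$\Phi(r\omega(\theta))\ll2^{-2j}\int_{|\xi-r\omega(\theta)|\le2^{j+\varepsilon N}}\Phi(\xi)\,d\xi .$$
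By (1.1) and (1.4), $|\det(\omega(\theta),\omega(\theta'))|\asymp|g'(\theta)-g'(\theta')|$. Thus (2.2) shows that each $\xi$ occurs for a set of $(r,\theta)$ of measure $\lessapprox2^j2^{-\kappa(i-j)}$. Also, by (2.4), the integral of $\Phi$ over $|\xi|\ll2^i$ is $\lessapprox2^{2i-f(i)-f(j)}$. After integration in $\theta$, this range therefore contributes $\lessapprox L2^{-\ell-2f(j)+F(j)-F(i)}$, as required. ∎

The losses in our estimates will be paid for by the quantity
$$V(a,b)=\min\{F(u)+F(v):\ a\le u,\ u+4K\le v\le b\},\qquad b-a\ge4K .$$
It can only increase when $[a,b]$ shrinks. The next lemma is the device from [OAI26] which is described in [BIY26].

**Lemma 2.2.** *(i) If $a\le j\le b-4K$ and $F(j)=\min_{[j,b-4K]}F$, then*
$$F(j)-\min_{[a,j]}F\le V(j,b)-V(a,b).$$
*(ii) If $a+4K\le j\le b$ and $F(j)=\min_{[a+4K,j]}F$, then*
$$F(j)-\min_{[j,b]}F\le V(a,j)-V(a,b).$$

**Proof.** Let $(u,v)$ attain $V(j,b)$; then $F(u)\ge F(j)$. Replacing $u$ by a minimum point of $F$ on $[a,j]$ gives a pair which is admissible for $V(a,b)$. This proves (i), and (ii) is symmetric. ∎

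Divide $\{0,\dots,N\}$ into consecutive blocks of $K$ integers, the last possibly shorter. Choose a minimum point of $F$ in each block, and let $J$ be the set of these points. For $j\in J$, let $R_j$ be the largest $d\in[0,N]$ such that
$$F(j)\le F(i)\quad\text{whenever}\quad j-d+2K<i<j+kd-2K.\tag{2.7}$$
For integers $0\le a<b\le N$ and $j\in J\cap(a,b]$, put
$$e(a,b)=\frac{b-a}{1+k},\qquad m(a,b)=a+e(a,b),\qquad d_j(a,b)=\min\big(R_j,\ j-a,\ \kappa(b-j)\big).$$
Then $b-m(a,b)=k\,e(a,b)$ and $d_j(a,b)\le e(a,b)$. Both $e$ and $d_j$ decrease when $[a,b]$ shrinks.

We now define the two quantities to be estimated. They involve a tolerance $\lambda$, and we always assume that $1\le\lambda\le2^{\tau^{5/2}N}$. Thus $\lambda^C$ and $2^{CU}$ are much smaller than $L^{1/2}$.

Let $W_a$ be the set of pairs $(x,y)$ with $x_1>y_1$ such that the dyadic intervals of length $2^{-a}$ containing $x_1$ and $y_1$ have disjoint closures, while their parents do not. On $W_a$ we have $2^{-a}<x_1-y_1<2^{2-a}$.

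Let $\mathcal P(a,b,\lambda)$ be the set of $(x,y)\in W_a\cap(Y_b\times Y_b)$ such that $\operatorname{sl}(x-y)$ lies

- within $\lambda2^{-e(a,b)}$ of $\Theta$, and
- within $\lambda2^{-d_j(a,b)}$ of each of $G(Q_j(x))$ and $G(Q_j(y))$, for every $j\in J\cap(a,b]$.

This set grows when $b$ decreases. Let $\nu_{a,b,\lambda}$ be the image of $(\mu\times\mu)|_{\mathcal P(a,b,\lambda)}$ under $\|x-y\|_X$. Our first quantity is
$$\mathcal E(a,b,\lambda)=2^{(3-2\kappa)a+b}\operatorname{col}_{2^{-b}}(\nu_{a,b,\lambda}).$$

For finite positive measures $\alpha,\alpha'$ in the plane, put
$$\begin{aligned}B_{w,\theta,r}(\alpha,\alpha')&=\iint\chi(2^wn(\theta)\cdot(x-y))\,e^{-ir\omega(\theta)\cdot(x-y)}\,d\alpha(x)\,d\alpha'(y)\\&=\frac1{2\pi}\int2^{-w}\hat\chi(2^{-w}u)\,(\hat\alpha\,\overline{\hat\alpha'})\big(r\omega(\theta)+un(\theta)\big)\,du .\end{aligned}\tag{2.8}$$
We write $B_{w,\theta,r}(\alpha)$ when $\alpha'=\alpha$. The form is positive semidefinite, so that
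$$2|B_{w,\theta,r}(\alpha,\alpha')|\le B_{w,\theta,r}(\alpha)+B_{w,\theta,r}(\alpha').\tag{2.9}$$

The second quantity depends on *data* $(a,b,\lambda,\beta)$, where $\beta\in[b-U,b]$ is an integer. When the data are fixed, we write $d_j=d_j(a,b)$. For $a\le h\le b$ and $Q\in\mathcal D_h$, let $\mu_{Q,\theta}$ be the restriction of $\mu^b$ to those $x\in Q$ with the following property:

> for every $j\in J\cap(h,b]$, the dyadic interval of length $2^{-\lceil d_j\rceil}$ containing $\theta$ is at distance at most $\lambda2^{-d_j}$ from $G(Q_j(x))$.

Observe that if $h<h'\le b$, $Q'\in\mathcal D_{h'}$ and $Q'\subset Q$, then
$$\mu_{Q,\theta}|_{Q'}\ \text{ is either }0\text{ or }\mu_{Q',\theta}.\tag{2.10}$$
For real $w\le\beta$, put $\rho(w)=2^{-\kappa(\beta-w)}$ and
$$S_{h,w}(r)=\int_{\Theta[\rho(w)]}\sum_{Q\in\mathcal D_h}B_{w,\theta,r}(\mu_{Q,\theta})\,d\theta,\qquad \mathcal M(h,w)=2^{\mathcal N(h,w)}\int_{2^\beta/A}^{2^\beta A}S_{h,w}(r)^2\,dr .$$
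Here
$$\mathcal N(h,w)=2(1-\kappa)w+c_1h+\frac{2\kappa^2}{1+\kappa}\,b,\qquad c_1=\frac{(1-\kappa)(1+2\kappa)}{1+\kappa}.$$
These coefficients satisfy
$$c_1\ge1-\kappa,\qquad \mathcal N(h,m(h,b))=(3-2\kappa)h+2e(h,b).\tag{2.11}$$
The constant $A\ge2$ is doubled on the right sides of Lemmas 2.5 and 2.6. This will happen $O(1)$ times, so we omit $A$ from the notation.

The *interval* of $\mathcal E(a,b,\lambda)$ is $[a,b]$, and that of $\mathcal M(h,w)$ is $[h,b]$. Since $\mathcal P(a,b,\lambda)$ has mass $\lessapprox2^{-f(a)}$ and $S_{h,w}\lessapprox2^{-f(h)}$, we have the trivial bounds
$$\mathcal E(a,b,\lambda)\lessapprox2^{b-a-2F(a)},\qquad \mathcal M(h,w)\lessapprox2^{2(b-h)-2F(h)}\quad\text{if }w\le m(h,b).\tag{2.12}$$

In Lemmas 2.3–2.7, we assume that the interval of the left side has length at least $K_1=10(1+k)K$.

**Lemma 2.3.** *If $j\in J\cap(a,b-K]$ and $d_j(a,b)=\kappa(b-j)$, then*
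$$\mathcal E(a,b,\lambda)\le L^C\,2^{F(j)-\min_{[j,b]}F}\,\mathcal E(a,j,C\lambda).$$

**Proof.** Write $e=e(a,b)$ and $\Gamma=2^{F(j)-\min_{[j,b]}F}$. The hypothesis implies that $j-a\ge e$.

Let $Q_1,Q_2\in\mathcal D_j$ be such that $Q_1\times Q_2$ meets $\mathcal P(a,b,\lambda)$. The slopes of the pairs in $Q_1\times Q_2$ differ by at most $C2^{-e}$. Hence $Q_1\times Q_2\subset\mathcal P(a,j,C\lambda)$, and all these slopes are within $C\lambda2^{-e}$ of one point $\theta_0\in\Theta$. By (1.2) and (2.1),
$$\big|\,\|x-y\|_X-\omega(\theta_0)\cdot(x-y)\big|\le L^{1/2}2^{-b}\qquad\text{on }Q_1\times Q_2 .$$
There are also $\theta_i\in G(Q_i)$ within $C\lambda2^{-\kappa(b-j)}$ of $\theta_0$, and (2.1) gives $|\omega(\theta_i)-\omega(\theta_0)|\le L^{1/2}2^{j-b}$.

We apply the last inequality in (2.3) to the images of $\mu^b|_{Q_i}$ under $x\mapsto\omega(\theta_0)\cdot x$, and then use (2.6) with $\ell=b-j$. This shows that, for any $t$,
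$$\mu^b\times\mu^b\{(x,y)\in Q_1\times Q_2:\ |\,\|x-y\|_X-t|\le2^{-b}\}\lessapprox L^2\,\Gamma\,2^{j-b}\mu(Q_1)\mu(Q_2).$$
If the set on the left is non-empty, then all distances between $Q_1$ and $Q_2$ are $t+O(2^{-j})$. Sum over $Q_1,Q_2$, and integrate in $t$ against $\nu_{a,b,\lambda}\le\nu_{a,j,C\lambda}$. The lemma follows from (2.3). ∎

**Lemma 2.4.** *Let $w=m(a,b)+\tau^2N$. Then*
$$\mathcal E(a,b,\lambda)\ll\mathcal E(a,b-U,4\lambda)+L^C\max_\beta\mathcal M(a,w),$$
*where $\mathcal M$ is formed with the data $(a,b,2\lambda,\beta)$.*

**Proof.** Write $e=e(a,b)$. On the triples with $(x,y)\in W_a$ and $\theta\in\Theta[2\lambda2^{-e}]$, consider the measure
$$2^{w-a}\chi(2^wn(\theta)\cdot(x-y))\sum_{Q,Q'\in\mathcal D_a}d\mu_{Q,\theta}(x)\,d\mu_{Q',\theta}(y)\,d\theta .$$
Let $\nu$ be its image under $\omega(\theta)\cdot(x-y)$.

On the support of this measure, $|\theta-\operatorname{sl}(x-y)|\le2^{-e}/L$. Thus (1.2) and (2.1) give $|\,\|x-y\|_X-\omega(\theta)\cdot(x-y)|\le2^{-b}$. By (1.3), the marginal in $(x,y)$ has density $\asymp1$ with respect to $\mu\times\mu$ on $\mathcal P(a,b,\lambda)$. The density is $\ll1$ everywhere, and vanishes outside $\mathcal P(a,b,4\lambda)$. Hence (2.3) yields
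$$\mathcal E(a,b,\lambda)\ll2^{(3-2\kappa)a}\int_{|r|\le2^b}|\hat\nu|^2\,dr,\qquad 2^{(3-2\kappa)a}\int_{|r|\le2^{b-U}}|\hat\nu|^2\,dr\ll\mathcal E(a,b-U,4\lambda).$$

It remains to consider $2^{b-U}\le r\le2^b$. The set $W_a$ is a union of products $Q\times Q'$, and only squares at distance $\ll2^{-a}$ from each other contribute to $\nu$. Also, $2\lambda2^{-e}\le\rho(w)$. By (2.9), therefore, $|\hat\nu(r)|\ll2^{w-a}S_{a,w}(r)$. We conclude by (2.11). ∎

**Lemma 2.5.** *If $j\in J$ and $h<j\le\min(h+d_j,\ w+2U,\ b-2K)$, then, up to a negligible term,*
$$\mathcal M(h,w)\le L^C\,2^{F(j)-\min_{[h,j]}F}\,\mathcal M(j,w).$$

**Proof.** Decompose each $\mu_{Q,\theta}$ into its restrictions to the squares of $\mathcal D_j$. Then $S_{h,w}$ becomes an integral in $\theta$ of a sum over pairs $Q',Q''\in\mathcal D_j$ which lie in a common square of $\mathcal D_h$. A term can be non-zero only if
$$|n(\theta)\cdot(c_{Q'}-c_{Q''})|\le2^{CU-j}$$
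and $\theta$ is within $2\lambda2^{-(j-h)}$ of both $G(Q')$ and $G(Q'')$. By (2.5) with $\ell=j-h$, for fixed $\theta$ each square takes part in at most
$$\Lambda=L^2\,2^{(1-\kappa)(j-h)+F(j)-\min_{[h,j]}F}$$
such pairs in either position.

Write $S_{h,w}=\sum_lS^l$, where $S^l$ collects the terms with $\lfloor2^j\omega(\theta)\cdot(c_{Q'}-c_{Q''})\rfloor=l$. For fixed $\theta$ and $l$, each square takes part in at most $2^{CU}$ pairs, because $\det(\omega(\theta),n(\theta))\asymp1$. Thus (2.9) and (2.10) give
$$|S^l(r)|\le2^{CU}S_{j,w}(r),\qquad\sum_l|S^l(r)|\le\Lambda S_{j,w}(r).$$

Each $S^l$ is the Fourier transform of a measure of mass $\ll1$, supported within $O(2^{-j})$ of $l2^{-j}$. Let $\psi\ge0$ be a smooth cutoff at scale $2^\beta$ which equals 1 on the range of $r$. Since $\beta-j\ge K$, the integral $\int\psi S^l\overline{S^{l'}}$ is negligible unless $|l-l'|\ll1$. Therefore, up to a negligible term,
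$$\int\psi S_{h,w}^2\ll\sum_l\int\psi|S^l|^2\le2^{CU}\Lambda\int\psi S_{j,w}^2 .$$
The factor $2^{(1-\kappa)(j-h)}$ in $\Lambda$ is absorbed by the normalization, since $c_1\ge1-\kappa$. ∎

The next lemma replaces the tubes by thinner ones. We put $D(h)=\max\{d_j:\ j\in J\cap(h,b]\}$.

**Lemma 2.6.** *If $w+U\le w'\le\min(\beta-kD(h),\ m(h,\beta))$, then, up to a negligible term,*
$$\mathcal M(h,w)\lessapprox\mathcal M(h,w').$$

**Proof.** The hypotheses imply that $\rho(w')\le2^{-D(h)}$ and $2^{w'}\rho(w')\le2^h$. Cover $\Theta[\rho(w)]$ by dyadic intervals $I$ which meet it and have length $|I|\asymp2^{-C_0\varepsilon N}\rho(w')$, where $C_0$ is a large constant. Since $\rho(w)\le2^{-\kappa U}\rho(w')\le|I|$, each $I$ lies in $\Theta[\rho(w')]$. By (2.1), if $C_0$ is large enough, the variation of $g'$ on $I$ is at most $2^{w'-\beta-\varepsilon N}$.

Fix $I$, a point $\theta'\in I$, and $Q\in\mathcal D_h$. The measure $\alpha=\mu_{Q,\theta}$ is the same for all $\theta\in I$. For $\theta\in I$ and $|u|\le2^{w+\varepsilon N}$, write
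$$r\omega(\theta)+un(\theta)=(r+\zeta)\omega(\theta')+u'n(\theta').$$
For $t\in I$ we have $n(t)=O(|I|)\,\omega(\theta')+(1+O(|I|))\,n(\theta')$. Hence (1.1) gives
$$|\zeta|\ll2^{w'}|I|\le2^h,\qquad |u'|\ll2^{w'-\varepsilon N},\qquad u'=\gamma(\theta)u+c(\theta),$$
where $\gamma(\theta)\asymp1$ and $|c(\theta_1)-c(\theta_2)|\asymp r|g'(\theta_1)-g'(\theta_2)|$.

Let $\mathrm{Av}_\zeta$ denote the average over $|\zeta|\le2^{h+\varepsilon N}$, and put
$$\Psi(u')=\mathrm{Av}_\zeta\,\big|\hat\alpha\big((r+\zeta)\omega(\theta')+u'n(\theta')\big)\big|^2 .$$
Since $\alpha$ is supported in a square of side $2^{-h}$, we have $|\hat\alpha(r\omega(\theta)+un(\theta))|^2\lessapprox\Psi(u')$, up to a negligible term. The range $|u|>2^{w+\varepsilon N}$ in (2.8) is also negligible.

By (2.2), a given value of $u'$ arises only from a set of $\theta\in\Theta[\rho(w)]$ of measure $\lessapprox\rho(w)$. Since $\hat\chi\gg1$ near 0, it follows that, up to negligible terms,
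$$\begin{aligned}\int_{I\cap\Theta[\rho(w)]}B_{w,\theta,r}(\alpha)\,d\theta&\lessapprox2^{-w}\rho(w)\int_{|u'|\ll2^{w'-\varepsilon N}}\Psi(u')\,du'\\&\ll2^{w'-w}\rho(w)\,\mathrm{Av}_\zeta\,B_{w',\theta',r+\zeta}(\alpha).\end{aligned}$$
Now $2^{w'-w}\rho(w)\lessapprox2^{(1-\kappa)(w'-w)}|I|$. Averaging over $\theta'\in I$ and summing over $I$ and $Q$, we get
$$S_{h,w}(r)\lessapprox2^{(1-\kappa)(w'-w)}\,\mathrm{Av}_\zeta\,S_{h,w'}(r+\zeta).$$
Since $h+\varepsilon N\le\beta-K$, Minkowski's inequality completes the proof. ∎

**Lemma 2.7.** *If $m(h,b)-2U\le w\le m(h,b)$, then*
$$\mathcal M(h,w)\ll\mathcal M(h+U,w)+2^{CU}\max_{h<q\le h+U}\mathcal E(q,b,2^{CU}\lambda).$$

**Proof.** Write out $S_{h,w}$ using the first line of (2.8).

Consider first the pairs $(x,y)$ for which the dyadic intervals of length $2^{-h-U}$ containing $x_1$ and $y_1$ have intersecting closures. Since $w\ge h+U$, only squares of $\mathcal D_{h+U}$ at distance $\ll2^{-h-U}$ from each other interact. By (2.9) and (2.10), these pairs contribute $\ll S_{h+U,w}(r)$.

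Each of the remaining pairs, or its transpose, belongs to exactly one $W_q$ with $h<q\le h+U$. The contribution of $W_q$ is the Fourier transform of a positive measure $\nu$, which is the image under $\omega(\theta)\cdot(x-y)$ of a measure on triples $(x,y,\theta)$. The transposed pairs give the complex conjugate.

Put $e=e(q,b)$. On the support of the measure on triples we have
$$|\theta-\operatorname{sl}(x-y)|\le2^{q-w}\le2^{CU-e},\qquad\operatorname{dist}(\theta,\Theta)\le\rho(w)\le2^{U-e}.$$
Recall that $d_j(q,b)\le\min(d_j,e)$. Hence $(x,y)\in\mathcal P(q,b,2^{CU}\lambda)$, and the marginal in $(x,y)$ is at most $2^{CU-e}\mu\times\mu$. By (1.2) and (2.1), $\omega(\theta)\cdot(x-y)$ differs from $\|x-y\|_X$ by at most $2^{CU-b}$. So (2.3) gives
$$\int_{|r|\ll2^b}|\hat\nu(r)|^2dr\le2^{CU-2e+b}\operatorname{col}_{2^{-b}}(\nu_{q,b,2^{CU}\lambda}).$$
Finally, $\mathcal N(h,w)\le\mathcal N(q,m(q,b))=(3-2\kappa)q+2e$ by (2.11). ∎

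We now iterate these estimates.

**Lemma 2.8.** *Take the data $(0,N,1,N)$. If $N-h\ge4K$ and $w\le m(h,N)$, then*
$$\mathcal M(h,w)\le2^{-V(h,N)+C\tau N}.$$

**Proof.** We construct a chain of quantities, starting with $\mathcal M(h,w)$. Each member is estimated by one of Lemmas 2.3–2.7, and the next member is the largest term on the right. We stop when the interval is shorter than $K_1$, or when the largest term is the negligible one. The lemmas are chosen as follows.

Suppose that we have reached $\mathcal E(a,b,\lambda)$. Let $j\in J$ minimize $F$ on the union of the blocks contained in $[a+K,b-K]$. This union is an interval which contains $[a+2K,b-2K]$. Hence, by (2.7),
$$d_j(a,b)=\min(j-a,\kappa(b-j)).$$

- If $j>m(a,b)$, we apply Lemma 2.3. Part (ii) of Lemma 2.2 holds for this $j$.
- If $j\le m(a,b)$, we apply Lemma 2.4. If this leads to $\mathcal M(a,w)$, we next apply Lemma 2.5 with the same $j$, for which part (i) of Lemma 2.2 holds. Since $j-a\ge K$, the resulting $\mathcal M(j,w)$ has $w\le m(j,b)$.

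Suppose that we have reached $\mathcal M(h,w)$ with $w\le m(h,b)$. Put $D=D(h)$ and $w'=\min(\beta-kD,m(h,\beta))$. If $w\le w'-U$, we first replace $w$ by $w'$, using Lemma 2.6. In either case we now have
$$\min(b-kD,\ m(h,b))-2U\le w\le m(h,b).$$

- If $D\le e(h,b)$, then $b-kD\ge m(h,b)$, and we apply Lemma 2.7.
- If $D>e(h,b)$, choose $j\in J\cap(h,b]$ with $d_j=D$. Then $j\le b-kD\le w+2U$. Also $h>b-(1+k)D$, so that $j-h<D$. We apply Lemma 2.5.

In the last case, note that $D>10K$ and that (2.7) holds with $d=D$. If $j-h<D-2K$, then $F(j)=\min_{[h,j]}F$. Otherwise $j+kD-2K>b-4K$, so that $F(j)=\min_{[j,b-4K]}F$, and part (i) of Lemma 2.2 holds.

The intervals in the chain are nested, and all have length at least $4K$. We have shown that at each use of Lemma 2.3 or Lemma 2.5, the exponent $F(j)-\min F$ is at most the corresponding increase of $V$.

It remains to add up the other losses. Lemma 2.3 shortens the interval by at least $K$, and Lemma 2.5 moves its left end to a new point of $J$. Each is therefore used at most $C/\tau$ times. Every passage from $\mathcal E$ to $\mathcal M$ is followed by Lemma 2.5, so there are at most $C/\tau$ passages in either direction. All these steps together lose a factor of at most $L^{C/\tau}=2^{C\tau N}$.

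Every other step either shortens the interval by $U$, or is a use of Lemma 2.6, which never occurs twice in a row. There are at most $C\tau^{-4}$ such steps, and each loses at most $2^{C\varepsilon N}$. Their total loss is again $2^{C\tau N}$. Throughout the chain $\lambda\ll2^{CU/\tau}$, so our standing assumption on $\lambda$ is satisfied.

Let $[a',b']$ be the last interval. If it is shorter than $K_1$, then (2.12) and (2.4) bound the last term by $2^{-V(a',b')+C\tau N}$. A negligible term obeys the same bound, since $V\le5N$. The increases of $V$ telescope, and the lemma follows. ∎

**Proof of Theorem 4.** Put $e=N/(1+k)$, $w=e+\tau^2N$ and $\sigma_1=\sigma/(4+4k)$. We use the data $(0,N,1,N)$.

For each class $Y$ of either measure, let $j_0$ minimize $F$ on $[\sigma_1N,N]$. By (2.4), $F(\lceil\sigma_1N\rceil)\le\sigma e/2+2\varepsilon N$, whereas $F(j)\ge\sigma e-O(1)$ for $j\ge e$. Hence $j_0<e$.

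Let $\mu_{Y,\theta}$ be the restriction of $\mu$ to those $x\in Y$ for which $\theta\in G(Q_j(x))$ for $j=j_0$ and which satisfy the condition defining $\mu_{Q,\theta}$ with $h=0$. Define $S^Y$ and $\mathcal M^Y$ in the same way as $S_{0,w}$ and $\mathcal M(0,w)$, using $\mu_{Y,\theta}$.

The additional condition is all that the proof of Lemma 2.5 requires in order to pass from $h=0$ to $j=j_0$. Moreover, $w\le m(j_0,N)$ and $V(j_0,N)\ge2F(j_0)$. Thus Lemma 2.8 gives
$$\mathcal M^Y\le2^{F(j_0)-V(j_0,N)+C\tau N}\le2^{-F(j_0)+C\tau N}\le2^{-\sigma\sigma_1N/2},\tag{2.13}$$
provided that $\tau$ is small enough.

Consider the measure
$$2^w\chi(2^wn(\theta)\cdot(x-y))\,d\mu_1(x)\,d\mu_2(y)\,d\theta.\tag{2.14}$$
Let $\nu_N$ be the image under $\|x-y\|_X$ of the part of (2.14) where $\operatorname{sl}(x-y)\in\Theta_N$. By (1.3), $\nu_N$ decreases to the image $\nu$ of
$$(x_1-y_1)^{-1}\,1_\Theta(\operatorname{sl}(x-y))\,d\mu_1(x)\,d\mu_2(y).$$
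It suffices to prove that $\nu$ is absolutely continuous.

Let $\tilde\nu_N$ be the image under $\omega(\theta)\cdot(x-y)$ of the part of (2.14) where $\theta\in\Theta_N$ and both $x$ and $y$ are retained in the measures $\mu_{Y,\theta}$ of their classes. We have $\Theta_N\subset\Theta[\rho(w)]$, and $\mathcal N(0,w)\ge2e$ by (2.11). The Cauchy–Schwarz inequality for the form (2.8), together with (2.13), gives
$$\int_{|r|\asymp2^N}|\hat{\tilde\nu}_N(r)|^2\,dr\ll2^{2w}\max_Y\int_{r\asymp2^N}S^Y(r)^2\,dr\le L^2\max_Y\mathcal M^Y\le2^{-cN}.\tag{2.15}$$
Here and below, $c>0$ is independent of $N$.

The two parts of (2.14) differ only if $x$ or $y$ was discarded, or if $\theta\in Z_x\cup Z_y$. Here $Z_x$ consists of the sets $\Theta_N\setminus G(Q_j(x))$ for $j\in J\cup\{j_0\}$, together with the $O(2^{-w})$-neighbourhood of the boundary of $\Theta_N$; the set $Z_y$ is defined similarly. Since $\Theta_N$ has $\ll2^e$ components, Lemma 2.1 gives $|Z_x|_1\lessapprox L^{-1}$.

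For fixed $x$, integrating (2.14) in $y$ gives a density in $\theta$ which is bounded by a constant times a local average of $\varrho_x$. By Hölder's inequality and Theorem A, the set $\{\theta\in Z_x\}$ has mass
$$\ll\int\|\varrho_x\|_{p_0}\,|Z_x|_1^{1-1/p_0}\,d\mu_1(x)\ll2^{-cN}.$$
The same holds for $\{\theta\in Z_y\}$. On the common part, (1.2) and (2.1) give
$$\big|\,\|x-y\|_X-\omega(\theta)\cdot(x-y)\big|\lessapprox2^{-N}/L.$$

Let $\phi$ be a Schwartz function such that $\hat\phi$ has compact support and equals 1 near 0. Put $\phi_N(t)=2^N\phi(2^Nt)$ and $\psi_N=\phi_N-\phi_{N-1}$. The last two estimates show that $\|\psi_N*(\nu_N-\tilde\nu_N)\|_1\ll2^{-cN}$. The measures $\tilde\nu_N$ are supported in a fixed bounded interval, so (2.15) gives $\|\psi_N*\tilde\nu_N\|_1\ll2^{-cN}$.

Now
$$\phi_N*\nu_N-\phi_{N-1}*\nu_{N-1}=\psi_N*\nu_N-\phi_{N-1}*(\nu_{N-1}-\nu_N).$$
The positive measures $\nu_{N-1}-\nu_N$ have summable masses. Hence $\phi_N*\nu_N$ converges in $L^1$. Its weak limit is $\nu$, which is therefore absolutely continuous. ∎

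## §3. PROOF OF THEOREM 3

Let $M_1<M_2<\dots$ be a rapidly increasing sequence of powers of 2. Put $\epsilon_1=1$, and let $\epsilon_{j+1}$ be a power of 2 with $\epsilon_{j+1}\asymp M_j^{2-p}$. Let $P_j$ be the piecewise linear function which interpolates $\theta^2$ at the multiples of $1/M_j$, and define
$$g(\theta)=4+\sum_{j\ge1}(\epsilon_j-\epsilon_{j+1})P_j(\theta),\qquad|\theta|\le1 .$$
Set $\|z\|_X=|z_1|\,g(z_2/z_1)$ for $|z_2|\le|z_1|$, and extend this by symmetry in the two coordinates. The function $g$ is even and convex, and $g-\theta g'\ge2\ge|g'|$. Hence $\|\cdot\|_X$ is a norm.

We first verify (0.1). If $t\ge2/M_i$, then $P_i'$ increases by at least $t$ over any interval of length $t$. So for $2/M_{j+1}\le t<2/M_j$ we have
$$g'(\theta+t)-g'(\theta)\ge\epsilon_{j+1}t\gg t^{p-1}.$$
Consequently, on an interval of length $t$ the function $g$ differs from every linear function by $\gg t^p$ somewhere. On the other hand, a cap of depth $\epsilon$ and diameter $\ell$ gives an interval of length $\gg\ell$ on which $g$ is within $O(\epsilon)$ of a linear function. Thus $\ell\ll\epsilon^{1/p}$.

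Next, let
$$g_j=4+\sum_{i<j}(\epsilon_i-\epsilon_{i+1})P_i+\epsilon_jP_j .$$
Since $|P_i-P_j|\le M_j^{-2}$ for $i>j$, we have $|g-g_j|\ll M_j^{-p}$. The linear pieces of $g_j$ have coefficients in $D_j^{-1}\mathbb Z$, where $D_j=M_j^2/\epsilon_j$. If $M_j$ grows fast enough, then $D_j\le M_j^2\log M_j$.

Fix $0<s<2-4/p$, and put $q_j=\lceil M_j^{ps/2}\rceil$. Let
$$A=\{x\in[0,1]:\ \operatorname{dist}(x,q_j^{-1}\mathbb Z)\le q_j^{-2/s}\ \text{ for all large }j\},\qquad E=A\times A,$$
where "large" means $j\ge j_0$ for a fixed $j_0=j_0(s)$. By [F85, Theorem 8.15], $\dim(A)=s/2$, so that $\dim(E)\ge s$.

For each large $j$, every element of $\Delta_X(E)$ is within $O(M_j^{-p})$ of $(q_jD_j)^{-1}\mathbb Z$. Therefore
$$|\Delta_X(E)|_1\ll q_jD_jM_j^{-p}\ll M_j^{ps/2+2-p}\log M_j .$$
The right side tends to 0 as $j\to\infty$, so $|\Delta_X(E)|_1=0$. Since $s$ may be taken arbitrarily close to $2-4/p$, the theorem follows. ∎
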